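\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{CorC}{Corollary C}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Que}[Thm]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CH}{\mathcal H}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CW}{\mathcal W}
\newcommand{\ul}{\underline}
\newcommand{\wt}{\widetilde}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Top}{\mathrm{Top}}
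\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\KSp}{\mathrm{KSp}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Sign}{Sign}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator*{\colim}{colim}

\title{Non-kinetic bundles with arbitrary odd-dimensional fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth bundle over the classifying space of a Lie group $G$ is non-kinetic if it
does not come from an action of $G$ on the fiber. We show that every closed oriented
manifold of dimension $4k+3\geq 7$ is the fiber of uncountably many non-kinetic
bundles over $BG$, for every non-trivial compact Lie group $G$, finite groups
included. For the circle and for cyclic groups of order at least $3$, the same holds
in all odd dimensions $\geq 7$, and in even dimensions $\geq 8$ if the first Betti
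number is positive. It follows from the construction that the Sullivan conjecture
fails for $B\Diff_\partial(D^n)$ for all $n\geq 6$. The main tool is a topological
$\R^6$-bundle over $\Sigma^6BU$ with prescribed Pontryagin classes, which we build
from congruence subgroups of symplectic groups.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $G$ be a compact Lie group, which may be finite, and let $W$ be a closed
connected oriented smooth manifold. A \emph{smooth $W$-bundle} is a fiber bundle
whose structure group is the group $\Diff(W)$ of orientation-preserving
diffeomorphisms. Such a bundle over $BG$ is also known as a homotopy coherent action
of $G$ on $W$. The following terminology and question come from Reinhold's paper
\cite{Re}.

\begin{Def}
A smooth $W$-bundle over $BG$ is \emph{kinetic} if it is isomorphic to the Borel
construction of a smooth action of $G$ on $W$. Otherwise it is \emph{non-kinetic}.
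\end{Def}

\begin{Que}\label{question}
Which pairs $(G,W)$ admit a non-kinetic smooth $W$-bundle over $BG$?
\end{Que}

Reinhold found examples for $G=SU(2)$ by twisting an action with an unstable Adams
operation, and he asked which fibers, if any, occur for $G=S^1$. Twisting needs an
action to start from, and one might expect a manifold without symmetries to have no
coherent symmetries either. For instance, a finite group $G$ that acts on a disc and
fixes its boundary acts trivially. Moreover, by Miller's solution of the Sullivan
conjecture \cite{Mi}, every map from $BG$ to a finite-dimensional complex is null.
We show that this expectation is wrong. In odd dimensions, non-kinetic bundles exist
for reasons that have nothing to do with the topology of the fiber.

Our bundles all come from one Euclidean bundle. Write $\Top(d)$ for the
homeomorphism group of $\R^d$. For $4i>n$, let
$\lambda_i\in H^{4i-n}(\Omega^nB\Top(d);\Q)$ be the class obtained by looping the
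Hirzebruch class $L_i$.

\begin{ThmA}
There is a map $\zeta\colon BU\to\Omega^6B\Top(6)$ such that
\[
\zeta^*\lambda_i=4^{i+1}\ch_{2i-3}\in H^{4i-6}(BU;\Q)\qquad\text{for all }i\geq2.
\]
\end{ThmA}

\begin{Rem}
Weiss \cite{We} discovered that $L_i$ can be non-zero on $\pi_{4i}B\Top(d)$ when
$2i>d$. Krannich and Kupers \cite[Corollary B]{KK} proved that it is non-zero for
all $i$ and all $d\geq6$. Theorem A is an integral, space-level refinement of this.
The refinement is essential for us, since the classifying space of a finite group is
rationally a point.
\end{Rem}

Bott periodicity and smoothing theory turn $\zeta$ into a smooth bundle of
$(2m-1)$-discs with trivialized boundary, one for each reduced $K$-theory class of
the base. We insert these bundles into $W$ and prove that over the classifying space
of a cyclic $p$-group, the result remembers half of the $K$-theory class
(Theorem \ref{detect}). This gives our answer to Question \ref{question}.

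\begin{ThmB}
Let $m\geq4$. Suppose that $W$ has dimension $2m-1$, or that it has dimension $2m$
and $b_1(W)>0$. Let $G$ be a non-trivial compact Lie group. If $m$ is odd, assume
that some element of $G$ of prime power order is not conjugate to its inverse.

Then there are $2^{\aleph_0}$ pairwise non-isomorphic non-kinetic smooth $W$-bundles
over $BG$. They are trivial as topological bundles. They remain non-kinetic and
pairwise non-isomorphic over $BC$ for a suitable finite cyclic subgroup $C\subset G$.
\end{ThmB}

In dimensions $7,11,15,\dots$ the answer to Question \ref{question} is therefore:
all pairs with $G\neq1$. The condition for odd $m$ holds for the circle, for cyclic
groups of order at least $3$, and for non-trivial groups of odd order. In
particular, every $W$ of odd dimension at least $7$ is the fiber of a non-kinetic
bundle over $BS^1$. The tautological classes of our bundles vanish in positive
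degrees, so they cannot be detected as in \cite{Re}.

The construction also shows that Miller's theorem does not extend to classifying
spaces of diffeomorphism groups of discs.

\begin{CorC}
Let $n\geq6$ and $k\geq0$ satisfy $n+k\equiv3\pmod 4$. For every non-trivial compact
Lie group $G$, the set $\pi_k\Map_*(BG,B\Diff_\partial(D^n))$ is uncountable.
\end{CorC}

Non-kinetic bundles for finite groups have been found only recently. Kang, Park and
Taniguchi \cite{KPT} construct them for cyclic groups of even order with certain
$4$-manifolds as fibers, Lin and Sha \cite{LS} give further $4$-dimensional examples
of order two, and Krannich and Randal-Williams \cite{KRW} give examples on spheres.
In these works the fiber is specially chosen. We know of no earlier result that
applies to every manifold of a given dimension.

The proofs use several ideas of others. Producing Euclidean bundles from framed
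self-embeddings of $\#^g(S^n\times S^n)$ minus a disc, and detecting them by
signatures, goes back to Weiss \cite{We}; see also \cite{Ku,KuRW2}. Section
\ref{poly} uses a variant of the numerical homotopy theory of Ekedahl \cite{Ek} and
Horel \cite{Ho}. Section \ref{completed} proves the symplectic analogue of results
of Calegari and Emerton \cite{CE,Cal}, using a device from Suslin and Wodzicki
\cite{SW}. The invariant in Section \ref{cyclic} is a family version of the
Kervaire--Milnor signature invariant. Cyclic and Pr\"ufer groups were combined with
family signatures by Galatius and Randal-Williams \cite{GRW2}.

\section{Recollections on signatures, framed discs and symplectic $K$-theory}

Limits, colimits, fibers and mapping spaces are meant in the homotopical sense, and
$\tau_{\leq k}$ denotes Postnikov truncation. We use Miller's theorem \cite{Mi} in
the following form. If $C$ is a finite group and $X$ is a finite-dimensional
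CW-complex, then evaluation $\Map(BC,X)\to X$ is an equivalence. By passing to
limits, the same holds for the space of sections of any fibration with fiber $X$.

\subsection{Signatures}
Let $\pi\colon P\to B$ be a bundle of compact oriented topological $2m$-manifolds,
closed or bounded by spheres. The flat bundle $\CH$ with fibers $H^m(P_b;\R)$
carries a non-degenerate $(-1)^m$-symmetric form. For even $m$ we split $\CH$ into
definite parts and put $\Sign(P)=(\CH^+-\CH^-)\otimes\mathbb C\in K^0(B)$. For odd
$m$ we choose a compatible complex structure and put $\Sign(P)=\overline\CH-\CH$. In
both cases $\overline{\Sign(P)}=(-1)^m\Sign(P)$. For closed fibers, the family
signature theorem \cite{RW} states that
\[
\int_\pi L_i(T_\pi P)=2^{2i-m}\ch_{2i-m}\Sign(P)\in H^{4i-2m}(B;\Q).
\]

\begin{Lem}\label{sign}
Let $N\to B$ be a bundle of compact topological $2m$-manifolds with boundary
$B\times S^{2m-1}$, and let $T_\pi N$ be framed. Suppose that on the boundary, the
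framing is obtained from one that is constant in $B$ by changing it over a disc by a
map $c\colon B\to\Omega^{2m-1}\Top(2m)=\Omega^{2m}B\Top(2m)$. Then for $2i>m$,
\[
c^*\lambda_i=\pm2^{2i-m}\ch_{2i-m}\Sign(N),
\]
with a sign that depends only on $m$.
\end{Lem}

\begin{proof}
Put $P=N\cup(B\times D^{2m})$. Then $T_\pi P$ is pulled back along a collapse map
$P\to B\times S^{2m}$ of fiberwise degree $\pm1$, from a bundle whose clutching
function is $c$ up to a factor that is constant in $B$. So
$\int_\pi L_i=\pm c^*\lambda_i$.
\end{proof}

\subsection{Framed discs}\label{discs}
A \emph{framed disc bundle} is a smooth $D^d$-bundle with a framing of its vertical
tangent bundle, both standard near the boundary. By the Alexander trick, it has a
canonical trivialization as a topological bundle. Comparing the framing with this
trivialization gives a map from the base to $\Omega^d\Top(d)$. For $d\geq5$,
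smoothing theory \cite{BL,KS} says that this identifies the base component of the
classifying space for framed disc bundles with $\Omega^d_0\Top(d)$. Boundary
connected sum corresponds to addition of loops.

\subsection{Symplectic $K$-theory}\label{ksp}
Write $\KSp(R)=B\Sp_\infty(R)^+$ and $\KSp=\KSp(\Z)$. For $R=\Z$ and $R=\Z/n$ this
is a simply connected infinite loop space of finite type. The map
$\KSp\to B\Sp_\infty(\R)\simeq BU$ classifies a complex bundle $\CH$, and we put
$h_i=\ch_i\CH$. Borel \cite{Bo} proved that $H^*(\KSp;\Q)=\Q[h_1,h_3,\dots]$, and
that this ring restricts isomorphically to the rational cohomology of every finite
index subgroup of $\Sp_{2g}(\Z)$, in a range of degrees that depends only on $g$ and
tends to infinity.

\begin{Lem}\label{nu}
There is a map $\nu\colon BU\to\KSp$ with $\nu^*h_i=2\ch_i$ for all odd $i$.
\end{Lem}

\begin{proof}
The classes $h_i$ identify $\KSp_\Q$ with a product of Eilenberg--Mac Lane spaces.
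By the arithmetic square, it thus suffices to find such a map to $\KSp^\wedge_p$ for
each prime $p$. Consider the self-map $1-\psi^{-1}$ of $BU$. After inverting $2$,
the bundle $\CH$ exhibits the $(-1)$-eigenspace of $\psi^{-1}$ on $BU$ as a direct
factor of $\KSp$ \cite[\S3]{FGV}. The map $1-\psi^{-1}$ lands in this factor, which
settles odd $p$.

The map $\KSp\to\KSp(\Z[\frac12])$ is a $2$-local equivalence \cite[\S3]{CDH}. After
$2$-completion, its target is the pullback of $BU\to B\Sp\leftarrow\KSp(\F_3)$,
where the first map is quaternionification \cite{BK}. Quaternionification kills
$1-\psi^{-1}$, so this map lifts to $\KSp^\wedge_2$.
\end{proof}

\section{Polynomial actions of symplectic groups}\label{poly}

Let $g\geq2$, put $\Gamma_g=\Sp_{2g}(\Z)$, and let $\Gamma_g(n)$ be the principal
congruence subgroup of level $n$. We write $\Gamma$ for a subgroup of finite index
in $\Gamma_g$. A statement holds \emph{virtually} if it holds after replacing
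$\Gamma$ by a subgroup of finite index. By Bass, Milnor and Serre \cite{BMS}, the
group $\Gamma$ contains some $\Gamma_g(n)$, its abelianization is finite, and each
of its finite-dimensional representations over $\Q$ virtually extends to the
algebraic group $\Sp_{2g}$.

We will show that actions of $\Gamma$ up to homotopy can virtually be made coherent,
in a canonical way. Ordinary obstruction theory does not suffice, since cohomology
classes of $\Gamma$ need not vanish virtually. We therefore arrange for the
obstructions to be polynomial.

Let $\CP$ be the category whose objects are the non-empty subsets $S\subset\Z^r$,
$r\geq0$, and whose morphisms are the maps given by polynomials with rational
coefficients. It has finite products, and $\Z$ and $\Gamma$ are group objects in it.
Put $\CO(S)=\CP(S,\Z)$. For a finitely generated abelian group $A$, define a
presheaf by $\ul A(S)=A\otimes\CO(S)$. This is exact in $A$. If all values of
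$f\in\CO(S)$ are divisible by $n$, then $f/n\in\CO(S)$. Hence
\begin{equation}\label{points}
\ul A(S)\longrightarrow A^S\quad\text{is injective.}
\end{equation}

\begin{Lem}\label{vanish}
Let $\Gamma$ act on a finitely generated abelian group $A$.
\begin{enumerate}
\item Virtually, the action extends to a map of presheaves
$\Gamma\times\ul A\to\ul A$. Every crossed homomorphism $\Gamma\to A$ virtually lies
in $\ul A(\Gamma)$.
\item For $i\geq2$, every cocycle in $\ul A(\Gamma^i)$ is virtually the coboundary
of an element of $\ul A(\Gamma^{i-1})$.
\end{enumerate}
\end{Lem}

\begin{proof}
Write $A=T\oplus A'$ with $T$ finite and $A'$ free. The subgroup that acts trivially
on $A/|T|A$ fixes $T$ and preserves $A'$, and the action on $A'$ is virtually
algebraic. This proves the first claim of (1). The second follows by applying it to
the action on $A\oplus\Z$ that a crossed homomorphism defines.

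For (2), we may assume that the cocycle is normalized, and treat $T$ and $A'$
separately. An element of $\ul T(\Gamma^i)$ is constant on $\Gamma_g(n)^i$ for some
$n$, so it vanishes there if it is normalized. By Zariski density,
$\ul{A'}(\Gamma^\bullet)\otimes\Q$ computes the cohomology of the reductive
algebraic group $\Sp_{2g}$, which is zero in positive degrees. So a normalized
cocycle with values in $A'$ is $\delta b$ for a normalized polynomial cochain $b$
with values in $A'\otimes\Q$. Since $i-1\geq1$, we have $b(1,\dots,1)=0$. Hence $b$
takes values in $A'$ on $\Gamma_g(n)^{i-1}$ for some $n$.
\end{proof}

We now consider presheaves of spaces on $\CP$, and regard spaces as constant
presheaves. A map $U\to V$ is an \emph{$\CO$-equivalence} if $U\times S\to V\times S$
induces an isomorphism on $H^*(-;\ul A)$ for all $S\in\CP$ and all finitely
generated $A$. These maps are closed under colimits and finite products. A presheaf
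$Z$ is \emph{local} if $\Map(-,Z)$ inverts them. A space is \emph{small} if it is
connected and nilpotent, and its homotopy groups are finitely generated and almost
all zero.

\begin{Lem}\label{local}
Every small space $X$ admits an $\CO$-equivalence $X\to\ul X$ to a local presheaf,
which is therefore functorial in $X$. The spaces $\ul X(S)$ are connected, and
$\ul X(\mathrm{pt})=X$. If $X$ is simple, then $\pi_i\ul X=\ul{\pi_iX}$. The functor
$X\mapsto\ul X$ preserves finite products and fiber sequences of small spaces.
\end{Lem}

\begin{proof}
Newton interpolation gives $\CO(\Z^q\times S)=\CO(\Z)^{\otimes q}\otimes\CO(S)$. So
the cochains of $K(\ul\Z,1)\times S=|\Z^\bullet\times S|$ with coefficients in
$\ul A$ form the cobar complex of the coalgebra $\CO(\Z)$, tensored with $\ul A(S)$.
The difference operator gives a cofree resolution
$0\to\Z\to\CO(\Z)\to\CO(\Z)\to0$. Thus the cobar complex, which consists of free
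abelian groups, has cohomology $\Z$ in degrees $0$ and $1$ and no other, and the
identity of $\Z$ generates $H^1$. It follows that $K(\Z,1)\to K(\ul\Z,1)$ is an
$\CO$-equivalence. Products and bar constructions give the same for
$K(A,n)\to K(\ul A,n)$ with $A$ free and $n\geq1$. For general $A=A_0/A_1$, use that
$K(A,n)$ is the homotopy quotient of $K(A_0,n)$ by $K(A_1,n)$.

A small space is a finite tower of principal $K(A,n)$-fibrations with $n\geq1$.
Suppose that $\ul X$ has been constructed and that $X'$ is the fiber of
$X\to K(A,n+1)$. This map extends uniquely to $\ul X\to K(\ul A,n+1)$. Let $\ul{X'}$
be the fiber of the extension, which is local. The pullback of $\ul{X'}$ along any
$T\to\ul X$ with $T\in\CP$ is $K(\ul A,n)\times T$. Its cohomology with coefficients
in $\ul{A'}$ is $H^*(K(A,n);A')\otimes\CO(T)$, canonically so because the structure
group is connected. The Leray spectral sequence of $\ul{X'}\times S\to\ul X\times S$
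therefore starts with $H^*(\ul X\times S;\ul{H^*(K(A,n);A')})$. It maps
isomorphically to that of $X'\times S\to X\times S$, so $X'\to\ul{X'}$ is an
$\CO$-equivalence.

The remaining claims can be read off from the construction. For a simple space, use
the Postnikov tower. For a fiber sequence $F\to X'\to X$, write $X'\to X$ as a
finite tower of principal fibrations, and restrict the tower to the base point.
\end{proof}

Let $\CC$ be an $\infty$-category with finitely many objects whose mapping spaces
are finite complexes. A \emph{small diagram} is a functor $X$ from $\CC$ to simply
connected small spaces. Put $X_j=\tau_{\leq j}X$. Then $X_j$ is the fiber of a map of
diagrams $\kappa\colon X_{j-1}\to K(\pi_jX,j+1)$; see \cite[\S7.2.2]{HTT}. Let $\pi$
be a functor from $\CC$ to finitely generated abelian groups. The cochains
$C^*(X;\pi)$ are the totalization of finite products of cochain complexes of spaces
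of finite type. So $H^*(X;\pi)$ is finitely generated in each degree, and
$C^*(X;\pi\otimes\CO(S))\simeq C^*(X;\pi)\otimes\CO(S)$.

For small diagrams $X$ and $X'$, define a presheaf by
\[
\ul\Map(X,X')(S)=\Map(\ul X\times S,\ul{X'})\simeq\Map(X,\ul{X'}(S)).
\]
Composition makes $\ul\Map(X,X)$ a monoid, and we write $\ul\Aut(X)$ for its
invertible components.

\begin{Lem}\label{maps}
Let $e\colon X\to X'$ be a map of small diagrams, and let $Z$ be its component in
$\Map(X,X')$. Then $Z$ is small. The sections of $\ul\Map(X,X')$ whose value at every
point lies in $Z$ form a presheaf equivalent to $\ul Z$. In particular, such a
section is homotopic to the constant section $e$.
\end{Lem}

\begin{proof}
Let $Z_j$ be the component of $e$ in $\Map(X,X'_j)$. We use induction on $j$. By the
remarks above, $\ul\Map(X,K(\pi_jX',j+1))$ is a product of Eilenberg--Mac Lane
presheaves of the form $K(\ul A,i)$. Write $\ul\Pi$ for its zero component. Let
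$\Phi$ be the fiber of $\kappa_*\colon\ul{Z_{j-1}}\to\ul\Pi$. By induction, it
consists of the maps to $X'_j$ whose truncation lies pointwise in $Z_{j-1}$.

Let $\Pi'\to\Pi$ be the covering that corresponds to the image of $\pi_1Z_{j-1}$,
and let $Q$ be its deck group. Then $Z_j\to Z_{j-1}\to\Pi'$ is a fiber sequence of
small spaces. Lemma \ref{local} and the fiber sequence $\ul Q\to\ul{\Pi'}\to\ul\Pi$
give a fiber sequence $\ul{Z_j}\to\Phi\to\ul Q$. By \eqref{points}, a section of
$\Phi$ lies in $\ul{Z_j}$ if and only if it does so at every point.
\end{proof}

Let $\mathbf B\Gamma$ be the bar construction of $\Gamma$ in presheaves. A
\emph{polynomial action} of $\Gamma$ on $X$ is a pointed map
$\mathbf B\Gamma\to\mathbf B\ul\Aut(X)$. Its value at a point is a coherent action
$B\Gamma\to B\Aut(X)$.

\begin{Pro}\label{action}
Let $X$ and $X'$ be small diagrams.
\begin{enumerate}
\item Every homomorphism $\phi\colon\Gamma\to\pi_0\Aut(X)$ is virtually induced by a
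polynomial action.
\item Suppose that $\Gamma$ acts polynomially on $X$ and $X'$. Let $Z$ be a
$\Gamma$-invariant component of $\Map(X,X')$ that is a simple space. Then $Z$
virtually has a homotopy fixed point.
\end{enumerate}
\end{Pro}

\begin{proof}
Consider a map of presheaves to $\mathbf B\Gamma$ with fiber $\ul Z$, where $Z$ is
small and simple. The finitely many successive obstructions to a section lie in the
groups $H^{i+1}(\mathbf B\Gamma;\ul{\pi_iZ})$ with $i\geq1$. These groups are
computed by the complexes $\ul{\pi_iZ}(\Gamma^\bullet)$, whose differential is the
usual one by \eqref{points}. So by Lemma \ref{vanish}, a section exists virtually.
Together with Lemma \ref{maps}, this proves (2).

For (1), we claim that there is virtually an element $u\in\pi_0\ul\Aut(X)(\Gamma)$
whose value at each point $\gamma$ is $\phi(\gamma)$. Assume this. The section
$u(\gamma)u(\gamma')u(\gamma\gamma')^{-1}$ over $\Gamma^2$ is trivial at every
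point, hence trivial by Lemma \ref{maps}. So $u$ is a homomorphism of presheaves
$\Gamma\to\pi_0\ul\Aut(X)$. By the same lemma, the fiber of
$\mathbf B\ul\Aut(X)\to\mathbf B\pi_0\ul\Aut(X)$ is $\ul Z$ for
$Z=B\Aut(X)_{\id}$. The first paragraph then provides the polynomial action.

We prove the claim by induction over the Postnikov tower. Let $X=X_j$, and let $u'$
be a solution for $X_{j-1}$. By Lemma \ref{vanish}, the action of $\Gamma$ on
$\pi=\pi_jX$ is virtually given by an automorphism $\rho$ of $\ul\pi$ over $\Gamma$.
The classes $u'^*\kappa$ and $\rho_*\kappa$ in
$H^{j+1}(X_{j-1};\pi)\otimes\CO(\Gamma)$ agree at every point, so they are equal.
Hence $u'$ and $\rho$ are induced by some $v\in\pi_0\ul\Aut(X)(\Gamma)$.

Put $H=H^j(X_{j-1};\pi)$. The elements of $\pi_0\ul\Aut(X)(S)$ that induce the
identity on $X_{j-1}$ and on $\pi$ form the image of a natural homomorphism from
$\ul H(S)$. Let $Q\subset\pi_0\Aut(X)$ be the image of $H$, with $\Gamma$ acting by
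conjugation through $\phi$. Then $v(\gamma)=b(\gamma)\phi(\gamma)$ for a function
$b\colon\Gamma\to Q$. The section $v(\gamma)v(\gamma')v(\gamma\gamma')^{-1}$ induces
the identity on $X_{j-1}$ and on $\pi$, and its values are those of $\delta b$. So
$\delta b\in\ul Q(\Gamma^2)$. By Lemma \ref{vanish}(2), virtually
$\delta b=\delta b'$ with $b'\in\ul Q(\Gamma)$. Then $b-b'$ is a crossed
homomorphism, so virtually $b\in\ul Q(\Gamma)$ by Lemma \ref{vanish}(1). Lift $b$ to
$\wt b\in\ul H(\Gamma)$ and put $u=\wt b^{-1}v$.
\end{proof}

\section{Framed self-embeddings in dimension six}

Let $\CM$ be the $\infty$-category of framed smooth $6$-manifolds with boundary
$\R^5$, with the framing standard near the boundary. A morphism is an embedding
relative to the boundary, together with a relative homotopy between the pulled back
framing and the given one. Boundary connected sum is a functor
$\natural\colon\CM\times\CM\to\CM$. It glues the two manifolds to a slab
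$\R^5\times[0,1)$ along two open discs in $\R^5\times\{1\}$.

Let $W_{g,1}$ be the complement of an open disc in $\#^g(S^3\times S^3)$, and let
$M_g$ be obtained by deleting a closed $5$-disc from its boundary. We fix a framing
of $M_1$, and frame $M_{g+1}=M_g\natural M_1$ inductively. Let
$\CA_g\subset\CM(M_g,M_g)$ consist of the morphisms whose underlying embedding is
isotopic to a diffeomorphism of $W_{g,1}$ that fixes the boundary. This is a
group-like monoid, and $\natural$ defines stabilization maps $\CA_g\to\CA_{g+1}$.
The next two lemmas are known; compare \cite{Ku,KuRW1,KuRW2}.

\begin{Lem}\label{pizero}
The action on $H=H_3(M_g)$ identifies $\pi_0\CA_g$ with a subgroup of finite index
in $\Gamma_g$.
\end{Lem}

\begin{proof}
By isotopy extension, the group $\Lambda$ of isotopy classes of the unframed
embeddings in question is $\pi_0\Diff_\partial(W_{g,1})/\pi_0\Diff_\partial(D^6)$.
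By Kreck \cite{Kr}, it is an extension of $\Gamma_g$ by $\Hom(H,S\pi_3SO(3))$, where
$S\pi_3SO(3)\cong\Z$ is the image of $\pi_3SO(3)$ in $\pi_3SO(4)$.

The space of framings of $M_g$ is $\Map_*(\bigvee^{2g}S^3,SO(6))$. Its components
are simply connected, since $\pi_4SO(6)=0$. So $\pi_0\CA_g$ is the stabilizer in
$\Lambda$ of a point of $\Hom(H,\pi_3SO(6))$. The subgroup $\Hom(H,S\pi_3SO(3))$ acts
on this set by translations. It acts freely and with finitely many orbits, because
$S\pi_3SO(3)\to\pi_3SO(6)\cong\Z$ is non-zero. The lemma follows.
\end{proof}

\begin{Lem}\label{boundary}
There are maps $c_g\colon B\CA_g\to\Omega^6_0B\Top(6)$, compatible with
stabilization up to homotopy, such that $c_g^*\lambda_i=4^{i-1}h_{2i-3}$ for
$i\geq2$.
\end{Lem}

\begin{proof}
By topological isotopy extension and the Alexander trick,
$\mathrm{Homeo}_\partial(W_{g,1})$ is equivalent to a union of components of the
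monoid of topological self-embeddings of $M_g$ relative to $\R^5$. So $B\CA_g$
carries a topological $W_{g,1}$-bundle with trivialized boundary, and a vertical
framing that is constant on one half of the boundary. On the other half, the framing
differs from the fixed one by a map $c_g$. Stabilization takes place on the first
half, so it does not change this map. Now apply Lemma \ref{sign}, using
$\ch_j(\overline\CH-\CH)=-2h_j$ for odd $j$. Replace $c_g$ by its inverse if the sign
requires it.
\end{proof}

\begin{Pro}\label{sections}
For $g\geq2$ and $k\geq1$ there are a subgroup $\Gamma\subset\pi_0\CA_g$ of finite
index and a map $s_{g,k}\colon B\Gamma\to\tau_{\leq k}B\CA_g$ that induces the
inclusion on fundamental groups. Virtually and up to homotopy, $s_{g,k+1}$ truncates
to $s_{g,k}$, and $s_{g+1,k}$ restricts to the stabilization of $s_{g,k}$.
\end{Pro}

\begin{proof}
Let $\CD_r\subset\CM$ be the full subcategory on the disjoint unions of a half-space
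with at most $r$ copies of $\R^6$. Let $E_M$ be the presheaf on $\CD_r$ represented
by $M$. Its values are the ordered configuration spaces of the interior of $M$. So
the mapping spaces of $\CD_r$ are finite complexes, and
$X^g=\tau_{\leq j}E_{M_g}$ is a small diagram for all $r$ and $j$.

Let $U$ range over the open subsets of $M$ that are equivalent to objects of
$\CD_r$. Those that contain a given configuration of at most $r$ points form a
cofiltered poset. Hence $E_M=\colim_UE_U$ by \cite[Theorem A.3.1]{HA}, and
$\End(E_M)=\lim_U\CM(U,M)$ is the $r$th stage of the embedding tower, as in
\cite{BW}. The manifold $M_g$ is built from a collar by attaching $3$-handles, so
its handle codimension is $3$ and the tower converges \cite{GW,GK}. The framings do
not affect this, since the space of framings of $U$ is a linear functor of $U$. So
the connectivity of $\CM(M_g,M_g)\to\End(E_{M_g})$ tends to infinity with $r$.

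The usual induction over handles, in which one removes $r+1$ parallel cocores,
writes $E_{M_g}$ as a finite colimit of representable presheaves. So for fixed $r$,
the connectivity of $\End(E_{M_g})\to\Map(E_{M_g},X^g)=\End(X^g)$ tends to infinity
with $j$. We choose $r$ and then $j$ so large that $\tau_{\leq k-1}\CA_g$ is a union
of components of $\tau_{\leq k-1}\Aut(X^g)$. By Lemma \ref{pizero} and Proposition
\ref{action}(1), the homomorphism $\pi_0\CA_g\to\pi_0\Aut(X^g)$ virtually comes from
a polynomial action. Truncating this action defines $s_{g,k}$.

Proposition \ref{action}(2), applied to the identity component of $\End(X^g)$, shows
that two such polynomial actions give virtually homotopic maps. Decreasing $r$ or
$j$ takes polynomial actions to polynomial actions. Hence $s_{g,k}$ is virtually
independent of all choices, and is compatible with $s_{g,k+1}$.

For stabilization, choose $r$ and $j$ large enough for both $g$ and $g+1$. Let
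$\CD'\subset\CD_r\times\CD_r$ consist of the pairs with at most $r$ discs in total,
so that we have $\natural\colon\CD'\to\CD_r$. The external product
$X^g\boxtimes X^1$ and the pullback $\natural^*X^{g+1}$ are small diagrams on
$\CD'^{\mathrm{op}}$. A subgroup $\Gamma\subset\Gamma_g$ of finite index acts
polynomially on both: on the first through $X^g$, and on the second through
$\Gamma_g\subset\Gamma_{g+1}$. The left Kan extension of $E_{M_g}\boxtimes E_{M_1}$
along $\natural$ is $\colim_{(U,U')}E_{U\natural U'}=E_{M_{g+1}}$, by two
applications of the covering argument above. Therefore
\[
\Map(X^g\boxtimes X^1,\natural^*X^{g+1})\simeq\End(X^{g+1}),
\]
compatibly with the actions of $\CA_g$ and $\CA_{g+1}$. The identity component is
simple, and it is $\Gamma$-invariant by Lemma \ref{pizero}. By Proposition
\ref{action}(2), it virtually has a homotopy fixed point. After truncation, this is
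a homotopy fixed point in $\tau_{\leq k-1}\CA_{g+1}$, where $\Gamma$ acts on one side
through $s_{g,k}$ and on the other through $s_{g+1,k}$. Such a fixed point is the
required homotopy.
\end{proof}

\section{Completed cohomology of symplectic groups}\label{completed}

Let $F_n$ be the fiber of $\KSp\to\KSp(\Z/n)$. It receives a map from
$B\Gamma_g(n)$. For a prime $p$, we order the levels by divisibility and put
\[
\wt H^i=\colim_nH^i(F_n;\F_p),\qquad\wt H^i_g=\colim_nH^i(\Gamma_g(n);\F_p).
\]

\begin{Pro}\label{comp}
For each $k$ there is a $g_0$, independent of $p$, such that $\wt H^k\to\wt H^k_g$
is an isomorphism for $g\geq g_0$.
\end{Pro}

\begin{proof}
For $R=\Z$ or $\Z/n$, let $\CW(R)$ be the semi-simplicial set of sequences of
pairwise orthogonal hyperbolic pairs in $R^{2g}$. Its set of $s$-simplices is
$\Sp_{2g}(R)/\Sp_{2(g-s-1)}(R)$, so $\CW(\Z)/\Gamma_g(n)=\CW(\Z/n)$. Mirzaii and van
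der Kallen \cite{MvdK} show that $\CW(R)$ is highly connected and that
$\Sp_{2g}(R)$ satisfies homological stability, in ranges that tend to infinity with
$g$ and are uniform in these rings $R$.

We use induction on $k$, the case $k=0$ being clear. For $t<k$ and large $g$, the
groups $\wt H^t_g$ are then independent of $g$. The conjugation action of $\Gamma_g$
on them is trivial, because $\KSp(\Z/n)$ is simply connected. Let
$\rho\colon\wt H^k_g\to\wt H^k_{g-1}$ be the restriction.

\emph{Step 1: $\rho(\gamma x)=\rho(x)$ for all $\gamma\in\Gamma_g$ and
$x\in\wt H^k_g$.} The stabilizers of the two vectors of the last hyperbolic pair are
$U^\pm\rtimes\Gamma_{g-1}$, where $U^\pm$ are Heisenberg groups. The level $n$
subgroup $U^\pm(n)$ is a central extension of $n\Z^{2g-2}$ by $n\Z$, so
$\colim_nH^{>0}(U^\pm(n);\F_p)=0$. Hence for a suitable $n$, the restriction of $x$
to $U^\pm(n)\rtimes\Gamma_{g-1}(n)$ is inflated from $\Gamma_{g-1}(n)$, and so it is
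fixed by $U^\pm$. This proves the claim for $\gamma$ in the subgroup generated by
$U^+$ and $U^-$. That subgroup is normalized by $\Gamma_{g-1}$ and generates
$\Gamma_g$ together with it, so it is normal. It contains the transvection along a
basis vector, so it is all of $\Gamma_g$.

\emph{Step 2: if $g$ is large and $\rho(\gamma x)=0$ for all $\gamma$, then $x=0$.}
The action of $\Gamma_g(n)$ on $\CW(\Z)$ gives a spectral sequence
\[
E_1^{s,t}(n)=\prod_{\CW_s(\Z/n)}H^t(\Gamma_{g-s-1}(n);\F_p),
\]
which converges to $H^{s+t}(\Gamma_g(n);\F_p)$ in the relevant range. Restriction to
stabilizers maps the cochain complex $C^*(\CW(\Z/n);H^t(\Gamma_g(n);\F_p))$ to its
$t$th row. Let $t<k$ and $s\leq k+1$. By induction, the finite-dimensional kernel
and cokernel of $H^t(\Gamma_g(n))\to H^t(\Gamma_{g-s-1}(n))$ die at some deeper
level. By conjugation, the same level works for all $s$-simplices. So in the colimit
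over $n$, the map of complexes is an isomorphism in this range. Since $\CW(\Z/n)$ is
highly connected, the colimit has $E_2^{s,t}=0$ for $0<s\leq k$ and $t<k$. Hence
$\wt H^k_g$ injects into $\colim_nE_1^{0,k}(n)$. The orbit of $x$ is finite, so the
hypothesis says that $x$ maps to zero there.

\emph{Step 3.} By Step 1, the element $\gamma x-x$ satisfies the hypothesis of Step
2. So $\Gamma_g$ acts trivially on $\wt H^k_g$. Now compare the Serre spectral
sequences of $\KSp\to\KSp(\Z/n)$ and $B\Gamma_g\to B\Sp_{2g}(\Z/n)$, in the colimit
over $n$. By homological stability and induction, the comparison map is an
isomorphism on the abutments and on the rows $t<k$ of $E_2$, in a range that tends
to infinity with $g$. By Zeeman's comparison theorem it is an isomorphism on
$E_2^{0,k}$, where it is the map $\wt H^k\to(\wt H^k_g)^{\Gamma_g}=\wt H^k_g$.
\end{proof}

\begin{Lem}\label{squares}
There is a map $t\colon\KSp\to\KSp$ that lifts to $F_n$ for every $n$ and satisfies
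$t^*h_i=8h_i$ for odd $i$.
\end{Lem}

\begin{proof}
Let $\iota$ be the involution of $\KSp(R)$ that negates the symplectic form, and put
$t=4(\id-\iota)$. We have $\iota^*\CH=\overline\CH$, which gives the formula. Choose
an integral quaternion of norm $n-1$. Multiplication by it is an isometry
$\langle-1\rangle^{\oplus4}\cong\langle1\rangle^{\oplus4}$ over $\Z/n$. Tensoring
with this isometry gives a homotopy $4\iota\simeq4\,\id$ on $\KSp(\Z/n)$. So $t$
becomes null in $\KSp(\Z/n)$.
\end{proof}

\section{Proof of Theorem A}

\begin{proof}
Let $Y$ be the universal cover of $\Omega^6_0B\Top(6)$. The homotopy groups of
$B\Top(6)$ are finitely generated by a theorem of Kupers \cite{Ku}, so $Y$ is a
simply connected $H$-space of finite type. Since $\Gamma$ has finite abelianization,
the composite of $s_{g,k}$ and $\tau_{\leq k}c_g$ virtually lifts to a map
$\beta_{g,k}\colon B\Gamma\to\tau_{\leq k}Y$. The lift is unique up to homotopy,
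because the deck transformations are homotopic to the identity. By Borel's theorem
and the compatibilities in Proposition \ref{sections}, there is a single ring
homomorphism
\[
b\colon H^*(Y;\Q)\longrightarrow H^*(\KSp;\Q)
\]
that agrees with $\beta_{g,k}^*$ in degrees $\leq k$ whenever $g$ is large compared
to $k$. Lemma \ref{boundary} gives $b(\lambda_i)=4^{i-1}h_{2i-3}$.

Let $I_k$ be the set of homotopy classes of maps $\KSp\to\tau_{\leq k}Y$ that induce
$t^*b$ in degrees $\leq k$. We claim that it is finite and non-empty. Choose a
rational equivalence $y\colon\tau_{\leq k}Y\to\Pi$ to a finite product of spaces
$K(\Z,i)$ with $2\leq i\leq k$. Any such $y$ is a finite tower of principal
fibrations with fibers $K(\Z/p,i)$, for various primes $p$ and $1\leq i\leq k$.
Since $\KSp$ has finite type, this shows that $I_k$ is finite.

Now choose $g$ so large that Borel's theorem and Proposition \ref{comp} apply in
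degrees $\leq k+1$. After multiplying $y$ by a positive integer, there is a map
$b'\colon\KSp\to\Pi$ whose restriction to $B\Gamma$ is homotopic to $y\beta_{g,k}$.
As $\Gamma$ is a congruence subgroup, $\beta_{g,k}$ is a lift of $b'$ along $y$ over
$B\Gamma_g(n)$ for some $n$.

We construct a lift of $b'$ over $F_n$ one stage of the tower at a time, replacing
$n$ by a multiple as needed. Suppose we have a lift to some stage whose restriction
to $B\Gamma_g(n)$ agrees with the given one. The next obstruction lies in
$H^{i+1}(F_n;\F_p)$ and vanishes on $\Gamma_g(n)$. By Proposition \ref{comp}, it
vanishes at a deeper level. The resulting lift differs from the given one over
$B\Gamma_g(n)$ by a class in $H^i(\Gamma_g(n);\F_p)$. At a deeper level this class
extends to $F_n$, and we correct the lift by it. After finitely many steps we obtain
a lift $F_n\to\tau_{\leq k}Y$ of $b'$. Composing it with a lift $\KSp\to F_n$ of $t$
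gives an element of $I_k$.

An inverse limit of finite non-empty sets is non-empty. So there is a map
$\beta\colon\KSp\to Y$ with $\beta^*=t^*b$. Let $\zeta$ be the composite of
$\beta\nu$ with the covering map. By Lemmas \ref{nu} and \ref{squares}, we get
$\zeta^*\lambda_i=4^{i-1}\cdot8\cdot2\,\ch_{2i-3}=4^{i+1}\ch_{2i-3}$.
\end{proof}

\section{Smooth bundles over classifying spaces of cyclic groups}\label{cyclic}

Let $m\geq4$ and $d=2m-1$. Looping $\zeta$ gives a map of $H$-spaces
\begin{equation}\label{f}
f\colon BU\simeq\Omega^{2m-6}_0BU\longrightarrow\Omega^{2m}_0B\Top(6)
\longrightarrow\Omega^{2m}_0B\Top(d)=\Omega^d_0\Top(d)
\end{equation}
with $f^*\lambda_i=4^{i+1}\ch_{2i-m}$ for $2i>m$. Let $B$ be a connected pointed
space. By Section \ref{discs}, each $x\in\wt K^0(B)$ determines a framed disc bundle
$D_x\to B$, and $D_{x+y}\cong D_x\natural D_y$.

If $M$ is a closed $d$-manifold, let $M_x\to B$ be obtained from $B\times M$ by
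replacing a disc with $D_x$. If $W$ has dimension $2m$ and $b_1(W)>0$, choose a
connected non-separating oriented hypersurface $M\subset W$, and a tube
$S^1\times D^d\subset W$ that meets it in $\{1\}\times D^d$. Let $W_x$ be obtained by
replacing the tube with $S^1\times D_x$. It contains $M_x$. In either dimension, the
Alexander trick trivializes $W_x$ topologically. The framing of $D_x$ covers this
trivialization by a map of vector bundles $\theta_x\colon T_\pi W_x\to TW$. In
particular, the tautological classes of $W_x$ vanish in positive degrees.

Put $\sigma(x)=x+(-1)^m\bar x$. The aim of this section is the following result.

\begin{Thm}\label{detect}
Let $W$ be as in Theorem B, let $C$ be a cyclic $p$-group, and let
$x,x'\in\wt K^0(BC)$. If there is an isomorphism of smooth bundles $W_x\cong W_{x'}$
that is the identity over the base point, then $\sigma(x)=\sigma(x')$.
\end{Thm}

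The proof compares two nullbordisms of a sphere bundle. Write $S_x$ for $(S^d)_x$.
The framing of $D_x$ and the standard framing of $TS^d\oplus\R$ give a framing of
$T_\pi S_x\oplus\R$. There is a bundle of cobordisms from $M_{x'}\sqcup S_y$ to
$M_{x'+y}$, which we call the \emph{trace}. To build it, choose a trivial disc
$D^d\subset M_{x'}$, remove $\operatorname{int}(D^d)\times(1,3]$ from
$M_{x'}\times[0,3]$, and glue in $D_y\times[2,3]$. For $M=S^d$ the trace is framed.
So the Pontryagin--Thom class $\alpha(x)\in\wt\pi^{-d}(B)$ of $S_x$ in stable
cohomotopy is additive in $x$.

Let $\xi$ be an oriented vector bundle of rank $2m+2$ over a connected space $Z$. A
\emph{$\xi$-structure} on a bundle $V$ of $2m$-manifolds is a bundle map
$T_\pi V\oplus\R^2\to\xi$. If $Z$ is a point, we call it a \emph{stable framing}. A
stable framing induces a $\xi$-structure for every $\xi$. Because of the trivial
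summand, cobordisms with $\xi$-structure can be reversed.

\begin{Lem}\label{index}
Suppose that $Z$ is homotopy equivalent to a complex of dimension less than $2m$.
Let $P\to B$ be a smooth bundle of closed $2m$-manifolds with a $\xi$-structure over
a finite complex. If $a$ is prime to $p$, then the operator
$\Psi_a=2\prod_{j=1}^m(a^j\psi^a-1)$ annihilates $\Sign(P)$ in $K^0(B;\Z_p)$.
\end{Lem}

\begin{proof}
The symbol of the signature operator defines a natural class in $K^0(X^{-\eta})$ for
every oriented vector bundle $\eta\to X$ of even rank. It is multiplicative in
$\eta$, and for $\eta=\R^2$ it is twice a generator. By the index theorem for
families \cite{At,AS}, the class $\Sign(P)$ is the pullback of the symbol along the
Pontryagin--Thom map $\Sigma^\infty_+B\to P^{-T_\pi P}$. So $2\Sign(P)$ is pulled
back along a stable map from the Thom spectrum $Z^{\R^2-\xi}$. The cells of this
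spectrum have dimensions between $-2m$ and $-1$. The Atiyah--Hirzebruch filtration
of its group $K^0(-;\Z_p)$ thus has $m$ quotients, on which $\psi^a$ acts by
$a^{-1},\dots,a^{-m}$.
\end{proof}

A class in $K^0(B)$ is \emph{constant} if it is pulled back from a point. The first
nullbordism exists unconditionally.

\begin{Lem}\label{filling}
For $y\in\wt K^0(BC)$ there are an integer $n\geq1$ and an acyclic map $B'\to BC$
with the following property. Over every connected finite complex $B$ mapping to
$B'$, the bundle $S_{ny}$ bounds a stably framed smooth bundle $N$ such that
$\Sign(N)=\pm2^{m+1}n\,\sigma(y)|_B$ up to a constant.
\end{Lem}

\begin{proof}
Let $u$ be the universal class on $BU$. We attach $g$ copies of $S^m\times S^m$ to a
cylinder on $S_u$, inside a trivial disc and with admissible framings in the sense
of \cite{GRW1}. The outgoing boundary $S_u^{(g)}$ is $S_u$ with its framing changed
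in that disc. The change is constant over $BU$ and becomes trivial after adding
$\R^2$. Let $\CN_g\to BU$ be the fibration whose fibers are the moduli spaces of
$(m-1)$-connected framed nullbordisms of the fibers of $S_u^{(g)}$.

Let $F$ be the fiber of $\alpha(u)\colon BU\to\Omega^\infty\mathbb S^{-d}$. The
Pontryagin--Thom construction gives a map $\colim_g\CN_g\to F$ over $BU$. Over the
base point it is the map from the stabilized moduli space to
$\Omega^\infty\mathbb S^{-2m}$, which is acyclic by \cite[Theorem 1.5]{GRW1}. So
$\colim_g\CN_g\to F$ is acyclic.

Stabilization does not change $\Sign$. Hence there is a class $s\in K^0(F)$ that
restricts to the signature of the universal nullbordism on every $\CN_g$. By Lemma
\ref{sign} and the formula for $f^*\lambda_i$, we have
$\ch_js=\pm2^{m+2}\ch_ju$ for positive $j\equiv m\pmod2$, with one sign for all $j$.
For the other $j$ we have $\ch_js=0$. So the class $\delta=s\mp2^{m+1}\sigma(u)$ has
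no Chern character in positive degrees. The base component $F_0$ has finite type, so
the integral classes $j!\ch_j\delta$ on $F_0$ are torsion for $j>0$.

Let $C_\infty\supset C$ be the Pr\"ufer $p$-group. For $j>0$ the group
$H^{2j}(BC_\infty;\Z)\cong\Z_p$ is torsion-free, and the classes $j!\ch_j$ together
detect $\wt K^0(BC_\infty)\cong\wt K^0(BS^1;\Z_p)$. Therefore $\delta$ becomes
constant under every map $BC_\infty\to F_0$. It remains to find
$z\in\wt K^0(BC_\infty)$ with $\alpha(z)=0$ and $z|_{BC}=ny$ for some $n\geq1$.
Indeed, we can then lift $z$ to $F_0$, restrict the lift to $BC$, and let $B'$ be
the pullback of $\colim_g\CN_g$.

For a finite subgroup $C'\subset C_\infty$, the Segal conjecture \cite{Car} embeds
$\wt\pi^{-d}(BC')$ into the finite group
\[
\bigoplus_{H\subset C'}\pi^s_d\big(B(C'/H)_+\big)^\wedge_p,
\]
compatibly with automorphisms of $C'$. Let $a=1+p|C|$, and write $[a]$ for the $a$th
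power automorphism. Then $[a]^*$ corresponds to $[a]_*^{-1}$, and $[a]_*$ acts on
$H_{2m-1}(C'/H;\Z)$ by $a^m$. The kernel of the Hurewicz map in degree $d$ is
annihilated by $e=\prod_{i=1}^d|\pi_i^s|$. So $e(a^m[a]^*-1)$ annihilates
$\wt\pi^{-d}(BC')$ for every $C'$. It also annihilates $\wt\pi^{-d}(BC_\infty)$,
which is the limit of these groups because the groups $\wt\pi^{-d-1}(BC')$ are
finite. Extend $y$ to a class $\wt y\in\wt K^0(BC_\infty)$ and put
$z=e(a^m[a]^*\wt y-\wt y)$. Since $\alpha$ is natural and additive, $\alpha(z)=0$.
Finally, $z|_{BC}=e(a^m-1)y$.
\end{proof}

The second nullbordism comes from the isomorphism.

\begin{Lem}\label{second}
In the situation of Theorem \ref{detect}, suppose that $\dim W=2m$. Let $\wt W$ be
the infinite cyclic cover dual to $M$, and put $\xi=T\wt W\oplus\R^2$. Over every
finite skeleton $B$ of $BC$, the bundle $S_{x-x'}$ bounds a smooth bundle $V$ with
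$\xi$-structure such that $\Sign(V)$ is constant.
\end{Lem}

\begin{proof}
Let $\phi\colon W_x\to W_{x'}$ be the isomorphism. We use $\theta_x$ to identify
$T_\pi W_x$ with $BC\times TW$. Then $\theta_{x'}\circ d\phi$ is a pointed map from
$BC$ to the space of bundle maps $TW\to TW$. This is the space of sections of a
bundle over $W$ whose fiber is the frame bundle of $W$. So by Miller's theorem,
$\theta_{x'}\circ d\phi$ is homotopic to $\theta_x$ relative to the base fiber. We
lift $\phi$, the two bundle maps and this homotopy to the infinite cyclic covers. We
also lift $M_x$ and $M_{x'}$, in the same way over the base point.

Now restrict to $B$, which we may assume has dimension at least $2$. By compactness,
some translate $M'$ of $M_{x'}$ in $\wt W_{x'}$ lies on the positive side of both
$M_{x'}$ and $\phi(M_x)$ in every fiber. Let $U$ be the region between $\phi(M_x)$
and $M'$, and let $U_0$ be the region between $M_{x'}$ and $M'$. These are smooth
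bundles of cobordisms, and $\theta_{x'}$ gives them $\xi$-structures. The trace $T$
from $M_{x'}\sqcup S_{x-x'}$ to $M_x$ has a $\xi$-structure that restricts to
$\theta_{x'}$, the framing and $\theta_x$ on its three boundary components. The
homotopy above lets us glue these structures to one on
\[
V=T\cup_{M_x}U\cup_{M'\sqcup M_{x'}}(-U_0),\qquad\partial V=S_{x-x'}.
\]

Since $\pi_1B=C$, the class $\Sign(V)$ is the image of the $C$-signature of the
monodromy action on the middle cohomology of the fiber. Novikov additivity
\cite[III, \S7]{AS} has a homological proof, so it applies to this action. It
expresses the $C$-signature as the sum of those of $T$, $U$ and $-U_0$. The
intersection form of $T$ is zero. Those of $U$ and $U_0$ are pulled back from the
homology of the fiber of $\wt W_{x'}$, on which $C$ acts trivially because the bundle
is topologically trivial. So $C$ acts trivially on their non-degenerate quotients,
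and $\Sign(V)$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{detect}]
If $W$ has odd dimension, then $(S^1\times W)_x=S^1\times W_x$. So we may assume that
$\dim W=2m$. Put $y=x-x'$, and choose $n$ and $B'$ as in Lemma \ref{filling}.

Let $B\to B'$ be a map from a connected finite complex. Its image in $BC$ lies in a
finite skeleton. Joining $n$ copies of the bundle $V$ from Lemma \ref{second} by
traces gives a nullbordism of $S_{ny}$ over $B$, with a $\xi$-structure and constant
signature. We reverse it and glue it to $N$. The result is a bundle $P$ of closed
manifolds with a $\xi$-structure, and $\Sign(P)=\pm2^{m+1}n\,\sigma(y)|_B$ up to a
constant. The connected non-compact manifold $\wt W$ has the homotopy type of a
complex of dimension less than $2m$. So Lemma \ref{index} shows that
$2^{m+1}n\,\Psi_a\sigma(y)$ vanishes in $\wt K^0(B;\Z_p)$.

The group $K^0(B';\Z_p)$ is the limit of its values on the finite subcomplexes,
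because these are compact. It equals $K^0(BC;\Z_p)$, because $B'\to BC$ is acyclic.
Hence $2^{m+1}n\,\Psi_a\sigma(y)=0$ in $\wt K^0(BC;\Z_p)=\wt K^0(BC)$, which is a
free $\Z_p$-module. For $a=1+p|C|$ the operation $\psi^a$ is the identity on this
module, so $\Psi_a$ is multiplication by a non-zero integer. Thus $\sigma(y)=0$.
\end{proof}

\section{Non-kinetic manifold bundles over $BG$}

To rule out actions, we use a standard argument from Smith theory.

\begin{Lem}\label{smith}
If a cyclic $p$-group $C$ acts smoothly on $W$ and the Borel construction
$W_{hC}\to BC$ is fiber homotopy trivial, then the action is trivial.
\end{Lem}

\begin{proof}
Suppose not. After passing to a subgroup, we may assume that the kernel $C_0$ of the
action has index $p$. There is a map $W_{hC}\to W$ that is an equivalence on the
fiber. The fiber of $W_{hC}\to W_{h(C/C_0)}$ is $BC_0$, so by Miller's theorem this
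map descends to $W_{h(C/C_0)}$. We may thus assume that $|C|=p$.

Now $H^*(W_{hC};\F_p)$ is free over $H^*(BC;\F_p)$. By the localization theorem, it
injects into $H^*(BC\times W^C;\F_p)$. So the top class of $W$ pulls back
non-trivially along $BC\times W^C\to W$. By Miller's theorem this map factors through
$W^C$ up to homotopy. Hence $W^C$ has the same dimension as $W$, and so $W^C=W$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem B]
Choose $c\in G$ of order $p^r>1$, not conjugate to $c^{-1}$ if $m$ is odd, and let
$C=\langle c\rangle$. There is a virtual character $v$ of $G$ of dimension zero with
$\sigma(v)(c)\neq0$. For even $m$, take a faithful character minus its dimension.
For odd $m$, use that characters separate conjugacy classes. Put $w=v\bar v$. For a
sequence $\varepsilon\in\{0,1\}^{\mathbb N}$, the series
\[
x_\varepsilon=v\sum_{i\geq0}\varepsilon_iw^i
\]
converges in the completed representation ring, which is $K^0(BG)$ \cite{ASe}. We
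have $\sigma(x_\varepsilon)=\sigma(v)\sum\varepsilon_iw^i$. Evaluation at $c$ extends
to a continuous ring homomorphism from $K^0(BC)$ to the discrete valuation ring
$\Z_p[\mu_{p^r}]$. It sends $\sigma(v)$ to a non-zero element, and $w$ to a non-zero
element of the maximal ideal. So the classes $\sigma(x_\varepsilon)|_{BC}$ are
pairwise distinct.

By Theorem \ref{detect}, no two of the bundles $W_{x_\varepsilon}|_{BC}$ are
isomorphic relative to the base fiber. Since $\pi_0\Diff(W)$ is countable, each
isomorphism class of bundles contains only countably many of them. So they represent
$2^{\aleph_0}$ isomorphism classes, from which we discard the trivial one. All these
bundles are topologically trivial. By Lemma \ref{smith}, the remaining ones are
non-kinetic over $BC$, and hence also over $BG$.
\end{proof}

\begin{proof}[Proof of Corollary C]
Put $d=n+k=2m-1$, so that $m\geq4$ is even. The map \eqref{f} factors through
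$\Omega^k\Omega^n\Top(n)$. So each $x\in\wt K^0(BG)$ gives an element of
$\pi_k\Map_*(BG,B\Diff_\partial(D^n))$. Under smoothing theory, the map
$\Omega^k\Omega^n\Top(n)\to\Omega^d\Top(d)$ takes a framed $D^n$-bundle over
$(D^k,\partial D^k)$ to its total space. Hence this element determines $D_x$ as a
smooth bundle with trivialized boundary and base fiber. By Theorem \ref{detect} for
$W=S^d$, the classes $x_\varepsilon$ give pairwise distinct elements.
\end{proof}

\section{Some open questions}

Theorem B does not cover simply connected manifolds of even dimension, and the
signature invariant has nothing to detect there. The basic case is the disc.

\begin{Que}
Let $p$ be an odd prime. Is every map $B(\Z/p)\to B\Diff_\partial(D^{2m})$ null?
\end{Que}

In dimensions $4k+1$, the map $\sigma$ vanishes for groups such as $\Z/2$ and
$SU(2)$, so our method gives no examples for them. It also does not reach dimension
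$5$.

\begin{Que}
Does every closed oriented manifold of dimension $4k+1\geq5$ occur as the fiber of a
non-kinetic bundle over $B(\Z/2)$?
\end{Que}

Finally, Theorem \ref{detect} is a lower bound, and one would like to know whether
it is sharp.

\begin{Que}
For a finite group $G$ and odd $d\geq7$, do the bundles $D_x$ form a subgroup of
finite index in $\pi_0\Map_*(BG,B\Diff_\partial(D^d))$?
\end{Que}

\end{document}
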